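\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\hchi}{\hat\chi}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[The natural boundary of the Ising susceptibility]{Ising correlations, the natural boundary of the susceptibility and its differential transcendence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
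The row and diagonal correlations of the square lattice Ising model are Toeplitz determinants of regular semi-classical weights, and so are governed by Painlev\'e and Garnier equations. We prove that the susceptibility, which is the sum of all the correlations, satisfies no algebraic differential equation, for any ferromagnetic couplings and on either side of the critical temperature. The main step is a proof of Nickel's conjecture that the circle $|\sinh 2\beta J|=1$ is a natural boundary of the isotropic susceptibility. It covers both phases and every wave vector, and it gives the exact exponents at the Nickel points. For unequal couplings we show that the whole boundary of the complex low temperature domain is a natural boundary, as is the boundary of the high temperature domain near the critical point.
\end{abstract}

\maketitle

\section{General Structures of the Ising Correlations}

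Place a spin $\sigma_v=\pm1$ at each site $v=(M,N)\in\Z^2$, with the energy
\[
 -\sum_{M,N}\left(J_1\sigma_{M,N}\sigma_{M+1,N}+J_2\sigma_{M,N}\sigma_{M,N+1}\right),\qquad J_1,J_2>0 .
\]
At the inverse temperature $\beta$ we write
\begin{equation}
 s_j=\sinh 2\beta J_j,\quad c_j=\cosh 2\beta J_j,\quad k=s_1s_2,\quad \kappa=s_1/s_2 .
\end{equation}
The critical point $\beta_c$ is given by $k=1$. The subscript $+$ will refer to $0<\beta<\beta_c$ and the subscript $-$ to $\beta>\beta_c$. With averages taken in the infinite volume plus state, the reduced susceptibility at the wave vector $q\in\R^2$ is
\begin{equation}
 \chi_\pm(\beta;q)=\sum_{v\in\Z^2}e^{-iq\cdot v}C(v),\qquad
 C(v)=\langle\sigma_0\sigma_v\rangle-\langle\sigma_0\rangle^2 .
\label{chi}
\end{equation}
The zero field magnetic susceptibility is $\beta\chi_\pm(\beta;0)$. In the isotropic case $J_1=J_2$ we put $s=s_1=s_2$.

The terms of (\ref{chi}) are among the oldest physical examples of averages over the unitary group. For instance when $\beta>\beta_c$ the diagonal correlation $\langle\sigma_{0,0}\sigma_{n,n}\rangle$ is the $n\times n$ Toeplitz determinant of the weight
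\[
 w(\zeta)=\left(1-k^{-1}\zeta^{-1}\right)^{1/2}\left(1-k^{-1}\zeta\right)^{-1/2},
\]
and the row correlation is that of a weight with four square root singularities \cite{MW}. Both weights belong to the regular semi-classical class of Forrester and Witte \cite{FW}. Jimbo and Miwa \cite{JM} found the sixth Painlev\'e equation for the diagonal correlation. Witte \cite{Wi} showed that the determinants of the whole class are $\tau$-functions of Garnier systems, and derived the discrete Garnier equations which generate them. Nonlinear recurrences are also available for the general $C(v)$, and have been used to compute very long series for $\chi_\pm$ \cite{ONGP}. The question which all of this leaves is whether the integrable structure survives the summation in (\ref{chi}), so that the susceptibility itself is characterised by some differential equation.

Wu, McCoy, Tracy and Barouch \cite{WMTB} expanded the susceptibility as a series of $n$-particle integrals. Guttmann and Enting \cite{GE} conjectured, from the anisotropic high temperature series, that it has a natural boundary and is not D-finite. Nickel \cite{Ni} found that in the isotropic case the $n$-th integral is singular at points of the form
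\begin{equation}
 s+s^{-1}=\cos\frac{2\pi j}{n}+\cos\frac{2\pi l}{n},\qquad j,l\in\Z ,
\label{Nickel}
\end{equation}
and conjectured that the circle $|s|=1$, on which these points are dense, is a natural boundary of the sum. Orrick, Nickel, Guttmann and Perk \cite{ONGP} extended his analysis and gave further evidence. Tracy and Widom proved that each low temperature integral is smooth up to the circle away from its Nickel points \cite{TW2}. They also established the natural boundary for the sum over the diagonal alone \cite{TW1}, and for related sums of Toeplitz determinants \cite{TW3}. To our knowledge the conjecture for the full sum has remained open, the obstacle being the control of infinitely many integrals at the boundary. A natural boundary does not in itself exclude a nonlinear differential equation, as the modular forms show, and Guttmann, Jensen, Maillard and Pantone \cite{GJMP} asked whether the susceptibility satisfies one.

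We settle both questions. Nickel's conjecture is proved in Theorem \ref{iso}, for both phases and all $q$, and the exact exponents are given in Proposition \ref{local}. Unequal couplings are treated in Theorem \ref{aniso}. In Theorem \ref{trans} we prove that for all $J_1,J_2>0$ neither $\chi_+(\beta;0)$ nor $\chi_-(\beta;0)$ satisfies an algebraic differential equation.

Two ideas are taken from earlier work. The derivation of the singularities from the large distance behaviour of the $n$-particle terms is that of \cite{ONGP}. The plan of showing that one term has an unbounded derivative, while Hadamard's inequality controls the sum of the later ones, is that of \cite{TW1}. What we add is the estimate (\ref{Abound}), which holds for all particle numbers at once, uniformly in the lattice direction and in a full neighbourhood of a boundary point. It is obtained by deforming the contours for each direction separately, before summing over the lattice.

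We now recall the two known results about the model that we use. For real $\theta$ put $x=e^{i\theta}$, and let $y=y(\theta)$ be the root in the unit disc of
\begin{equation}
 s_2y^2-2(c_1c_2-s_1\cos\theta)y+s_2=0 .
\label{curve}
\end{equation}
This is an even function of $\theta$. We define
\begin{gather}
 \Delta(\theta)=c_1c_2-s_1\cos\theta-s_2y=\tfrac12s_2(y^{-1}-y),
\\
 G(\theta,\tilde\theta)=\frac{(x-\tilde x)(y-\tilde y)}{(1-x\tilde x)(1-y\tilde y)}
 =-\frac{x\tilde x}{\kappa y\tilde y}\left(\frac{y-\tilde y}{1-x\tilde x}\right)^2 ,
\label{G}
\end{gather}
where the last equality follows from (\ref{curve}), and we abbreviate $G_{ij}=G(\theta_i,\theta_j)$. The $n$-particle term is
\begin{equation}
 f_n(M,N)=\frac{k^{\lfloor n/2\rfloor}}{n!}\int_{[-\pi,\pi]^n}\prod_{i<j}G_{ij}\prod_{j=1}^n\frac{x_j^My_j^{|N|}\,d\theta_j}{2\pi\Delta(\theta_j)} .
\label{fn}
\end{equation}

\begin{proposition}[\cite{WMTB},\cite{PT},\cite{Ya}; see also \cite{ONGP}]
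Let $\cN_+=\{1,3,5,\ldots\}$, $\cN_-=\{2,4,6,\ldots\}$ and $\xi_\pm=(1-k^{\pm2})^{1/4}$. For $\beta>0$, $\beta\neq\beta_c$, and all $v\in\Z^2$,
\begin{equation}
 C(v)=\xi_\pm\sum_{n\in\cN_\pm}f_n(v).
\end{equation}
\end{proposition}

\begin{proposition}[\cite{PT},\cite{Ya}]\label{Pfaff}
Write $y_j=e^{-\gamma_j}$ and $g_{ij}=\kappa^{1/2}\sin\frac12(\theta_i-\theta_j)/\sinh\frac12(\gamma_i+\gamma_j)$, so that $g_{ij}^2=G_{ij}$. For even $n$,
\begin{equation}
 \det[g_{ij}]_{i,j=1,\ldots,n}=\prod_{i<j}G_{ij} .
\label{det}
\end{equation}
\end{proposition}

The identity (\ref{det}) is the square of the product formula for the Pfaffian of the Jacobi function $\mathrm{sn}$. Both sides are rational in $\kappa,x_j,y_j$, so it persists under the analytic continuations in $\beta$ and $\theta_j$ made below. The same is then true of the following consequence.

\begin{lemma}\label{Had}
Suppose that $|G_{ij}|\leq B$ for $1\leq i,j\leq n$, where $B\geq1$. If $0\leq m\leq n$ and $n-m$ is even then
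\begin{equation}
 \prod_{i<j\leq n}|G_{ij}|\leq B^{(m+1)n}n^{n/2}\prod_{i<j\leq m}|G_{ij}| .
\end{equation}
\end{lemma}
\begin{proof}
The factors with $i\leq m<j$ contribute at most $B^{mn}$. By (\ref{det}) those with $m<i<j$ form a determinant of size $n-m$ whose entries have modulus at most $B^{1/2}$. Hadamard's inequality bounds it by $(nB)^{n/2}$.
\end{proof}

The letters $c$ and $C$ will denote positive constants whose values may change. We use repeatedly that $\sum_nC^nn^{n/2}/n!$ converges for every $C$.

\section{The Complex Temperature Domains}

Put
\begin{equation}
 Q(\theta,\psi)=c_1c_2-s_1\cos\theta-s_2\cos\psi ,
\end{equation}
and let $\cZ$ be the closed set of those $\beta\in\C$ for which $Q$ has a zero in $\R^2$. Since $c_1^2c_2^2-(s_1+s_2)^2=(1-k)^2$, the only point of $\cZ$ in $[0,\infty)$ is $\beta_c$. Let $\Omega_+$ and $\Omega_-$ be the components of $\C\setminus\cZ$ containing $[0,\beta_c)$ and $(\beta_c,\infty)$ respectively. We remove the algebraic factor $\xi_\pm$ and study
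\begin{equation}
 \hchi_\pm=\chi_\pm/\xi_\pm=\sum_{n\in\cN_\pm}\sum_{v\in\Z^2}e^{-iq\cdot v}f_n(v) .
\label{hchi}
\end{equation}

\begin{proposition}\label{holo}
The series (\ref{hchi}) converges absolutely and locally uniformly in $\Omega_\pm$, and its sum is holomorphic there.
\end{proposition}
\begin{proof}
For $\beta\notin\cZ$ and real $\theta$ the equation (\ref{curve}) has no root on the unit circle. Its roots have product one, unless $s_2=0$ when the only root is zero. So there is exactly one root in the disc, it is simple, and therefore $\Delta\neq0$. For $\beta$ in a compact subset of $\Omega_\pm$ there is thus an $\eta>0$ such that $y$ and $1/\Delta$ are holomorphic for $|\im\theta|\leq\eta$, with $|y|\leq e^{-\eta}$. As $y$ is even, $y-\tilde y$ vanishes on $\theta+\tilde\theta\in2\pi\Z$, where $1-x\tilde x$ has a simple zero. Hence $G$ is holomorphic and bounded on the product of two such strips. Moving the contours to $\im\theta_j=\eta\sgn M$ and applying Lemma \ref{Had} with $m=0$ or $1$ we obtain $|f_n(M,N)|\leq C^nn^{n/2}e^{-\eta(|M|+|N|)}/n!$.
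\end{proof}

In the isotropic case $c_1c_2=1+s^2$ and everything depends on $s$ alone, so we take $s$ as the variable. Then $\cZ$ is the circle $|s|=1$, and the proposition holds with $\Omega_+=\{|s|<1\}$ and $\Omega_-=\{|s|>1\}$. From now on $q$ is arbitrary if $J_1=J_2$, and $q=0$ if $J_1\neq J_2$. A point of $\partial\Omega_\pm$ will be called {\it regular} in the following cases.
\begin{enumerate}
\item[(i)] $J_1=J_2$, and the point $s_0$ satisfies $s_0^4\neq1$.
\item[(ii)] $J_1\neq J_2$, at the point $\beta_0$ we have $k\neq0$ and $\kappa\notin\R$, and for $\theta_0=0$ or $\theta_0=\pi$ the function
\[
 W_0(\beta)=(c_1c_2-s_1\cos\theta_0)/s_2
\]
satisfies $W_0(\beta_0)\in(-1,1)$ and $W_0'(\beta_0)\neq0$. Here we allow $J_1$ and $J_2$ to be exchanged first, which changes neither $\Omega_\pm$ nor $\hchi_\pm$. We call $\theta_0$ the {\it type} of the point.
\end{enumerate}
The {\it order} of a regular point is the least $n\in\cN_\pm$ for which there is $(\theta,\psi)\in\R^2$ with
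\begin{equation}
 Q(\theta,\psi)=0,\qquad n(\theta,\psi)\in q+2\pi\Z^2 ,
\label{order}
\end{equation}
and it is $\infty$ if there is no such $n$. For $J_1=J_2$ and $q=0$ the condition (\ref{order}) is (\ref{Nickel}).

\begin{lemma}\label{dense}
Let $J_1\neq J_2$. The set $\partial\Omega_\pm$ has no isolated points, and all of its points outside a discrete subset of $\C$ are regular. The regular points near $\beta_c$ are of type $0$.
\end{lemma}
\begin{proof}
At a point $\beta_0\in\cZ$ we have $c_1c_2=s_1X+s_2Y$ for some $(X,Y)\in[-1,1]^2$, and $s_1,s_2$ do not both vanish. The entire function $c_1c_2-s_1X-s_2Y$ equals $1$ at $\beta=0$. By Hurwitz's theorem a suitable small change of $(X,Y)$ within the square gives it a zero near $\beta_0$ and different from $\beta_0$. So $\cZ$ has no isolated points, and neither has $\partial\Omega_\pm$.

Let $\beta_0\in\partial\Omega_\pm$, and discard the discrete set $k=0$. If $\kappa(\beta_0)\notin\R$ then for $\beta$ near $\beta_0$ the equation $c_1c_2=s_1X+s_2Y$ has a unique real solution, which is continuous in $\beta$. As $\beta_0$ is not interior to $\cZ$, the point $(X,Y)$ lies on the boundary of the square. The corners account for a discrete set of $\beta_0$, and so do the critical points of the non-constant functions $W_0$. All the other such $\beta_0$ are regular.

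If $\kappa(\beta_0)\in\R$ then $E=c_1c_2/s_2$ is real and $|E|\leq1+|\kappa|$. With $u=|\kappa|s_2^2$ we have $E^2=1+\kappa^2+|\kappa|(u+u^{-1})$, so that $u<0$ or $|u|=1$. In the first case $s_1,s_2$ are imaginary. Then $c_1,c_2$ are both real if $\re\beta_0=0$ and both imaginary otherwise. Thus $c_1c_2=Es_2$ is real as well as imaginary, and $\beta_0$ lies in the discrete set $c_1c_2=0$.

In the second case $\bar s_1s_2=\pm1$. If the real analytic set defined by this equation were not discrete it would contain a smooth arc. Logarithmic differentiation along the arc gives $J_1|c_1/s_1|=J_2|c_2/s_2|$. On the arc $|c_1/s_1|^2=|1+s_1^{-2}|=|c_2|^2$, and therefore $|s_2|=J_2/J_1$. Then $\kappa=\pm|s_2|^{-2}$ is constant on the arc and hence everywhere, which is false for $J_1\neq J_2$.

Finally at $\beta_c$ the only solution in the square is $(X,Y)=(1,1)$, so at nearby points of $\cZ$ neither $X$ nor $Y$ can be $-1$.
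\end{proof}

In the isotropic case $E=s+s^{-1}$ is a local co-ordinate at each regular point. We have $\hchi_\pm(\bar s)=\overline{\hchi_\pm(s)}$, and the substitution $(x,y)\mapsto(-x,-y)$ shows that $s\mapsto-s$ multiplies $f_n(M,N)$ by $(-1)^{n(M+N)}$. The latter symmetry leaves $\hchi_-$ unchanged and replaces $q$ by $q+(\pi,\pi)$ in $\hchi_+$. Both symmetries preserve orders. We therefore assume, without loss of generality, that
\begin{equation}
 E_0=s_0+s_0^{-1}\in(0,2),\qquad \Omega_\pm=\{\im E>0\}\ \text{near } s_0 .
\label{norm}
\end{equation}

For a disc $\D$ centred at the origin we write $\D^+=\{\lambda\in\D:\im\lambda>0\}$. Such discs will be shrunk finitely many times without change of notation. We put $y=e^{i\psi}$, denote $\theta$-derivatives of $\psi$ by primes, and introduce the phase
\begin{equation}
 \Phi(\theta)=\mu\theta+\psi(\theta),\qquad\mu\in\R ,
\end{equation}
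so that $x^My^N=e^{iN\Phi}$ when $\mu=M/N$. Its imaginary part $\mu\im\theta-\log|y|$ is single valued wherever $y$ is.

\begin{lemma}\label{contour}
Fix a regular point. Let $\mu_0\in[-2,2]$ if $J_1=J_2$, and $\mu_0=0$ otherwise. There are a local co-ordinate $\lambda\in\D$, centred at the point, in which $\Omega_\pm$ is $\D^+$, an open annulus $U\subset\C/2\pi\Z$, and a smooth closed curve $\vartheta(t)$, $|t|\leq\pi$, in $U$ with the following properties.
\begin{enumerate}
\item[(i)] The functions $y^{\pm1}$ and $1/\Delta$ continue holomorphically to $U\times\D$, and $G$ to $U\times U\times\D$. For $\lambda\in\D^+$ all the integrations in (\ref{fn}) may be taken along $\vartheta$.
\item[(ii)] For $\mu=\mu_0$ and $\lambda=0$ the point $\vartheta(0)$ is a critical point of $\Phi$, the critical value is real, and $\im\Phi(\vartheta(t))\geq ct^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
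{\it Unequal couplings.} By (\ref{curve}) we have $\cos\psi=W$, where $W=W_0+\kappa(\cos\theta_0-\cos\theta)$. Let $\epsilon$ be the sign of $\cos\theta_0\im\kappa(\beta_0)$. For real $\theta$ and $\beta$ near $\beta_0$,
\begin{equation}
 \epsilon\im W=\epsilon\im W_0+|\im\kappa|\,(1-\cos(\theta-\theta_0)) .
\label{ImW}
\end{equation}
Hence for $\theta$ in a thin strip $U$ about the real axis, and $\beta$ near $\beta_0$, the value $W$ stays in a compact part of the plane cut along $(-\infty,-1]\cup[1,\infty)$. Define $\psi=-\epsilon\arccos W$ with the principal branch. Then $\im\psi$ has the sign of $\epsilon\im W$ and is comparable with it. We take
\[
 \lambda=\psi(\theta_0;\beta)-\psi_0,\qquad\psi_0=\psi(\theta_0;\beta_0)\in\R ,
\]
which is a co-ordinate because $W_0'(\beta_0)\neq0$. If $\im\lambda>0$ then (\ref{ImW}) shows that $\beta\notin\cZ$ and that $e^{i\psi}$ is the root in the unit disc. If $\im\lambda\leq0$ it shows that $W\in(-1,1)$ for some real $\theta$ near $\theta_0$, so that $\beta\in\cZ$. Thus $\Omega_\pm$ is $\D^+$. Now $\Delta=-is_2\sin\psi\neq0$, and $G$ is holomorphic by the last expression in (\ref{G}) since $y$ is even. With $\vartheta(t)=\theta_0+t$, property (ii) follows from (\ref{ImW}).

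{\it Equal couplings.} We take $\lambda=E-E_0$, and (\ref{curve}) reads $\cos\theta+\cos\psi=E$. In a thin strip $S$ about the real axis of $\C/2\pi\Z$ the only branch points of $y$ are $\pm\alpha(E)$, where $\cos\alpha(E)=E-1$ and $\alpha_0=\alpha(E_0)\in(0,\pi)$. Let $S_E$ be $S$ slit vertically downwards from $\alpha(E)$ and upwards from $-\alpha(E)$. For $\im E>0$ we have $\im\alpha(E)<0$, so the annulus $S_E$ contains the real circle, and $y$ continues to an even holomorphic function on it. By the last expression in (\ref{G}) the integrand of (\ref{fn}) is holomorphic on $S_E^n$.

Let $U$ be $S$ with the closed $r$-neighbourhoods of the two slits of $S_{E_0}$ removed, where $r$ is small. If $\D$ is small enough then $U\subset S_E$ for all $\lambda\in\D$. The roots of (\ref{curve}) are then distinct on $U\times\D$, so $y$ extends from $U\times\D^+$ to $U\times\D$ and remains even. This proves (i) for any curve going once round $U$ in the positive direction. It remains to find a curve with property (ii) in $S_{E_0}$, since $r$ can be chosen afterwards.

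At $E=E_0$ we have $0<y<1$ for $\alpha_0<|\theta|\leq\pi$. For $-\alpha_0<\theta<\alpha_0$ the limit from $\im E>0$ is $\psi=-\arccos(E_0-\cos\theta)\in(-\pi,0)$, and differentiation gives
\begin{equation}
 \psi'=\frac{\sin\theta}{|\sin\psi|},\quad
 \psi''=\frac{E_0(1-\cos\theta\cos\psi)}{|\sin\psi|^3}>0,\quad
 \partial_\lambda\psi=\frac1{|\sin\psi|},\quad
 \Delta=is_0|\sin\psi| .
\label{psi}
\end{equation}
So $\psi'$ increases from $-\infty$ to $\infty$, and $\Phi$ has exactly one critical point $t_*$ in this interval. Consider the curve $\theta=t+i\delta h(t)$, where $\delta>0$ and $h$ is a smooth real periodic function equal to $t-t_*$ near $[-\alpha_0,\alpha_0]$. It passes above $\alpha_0$ and below $-\alpha_0$, and so lies in $S_{E_0}$ for small $\delta$. We estimate $\im\Phi$ on three ranges of $t$.

Near $\alpha_0$ the square of $\gamma=-\log y$ is holomorphic, is real on the real axis, and has a simple zero with positive derivative. In a small half disc above $\alpha_0$ we thus have $\im\gamma^2\geq c\im\theta$, and $\gamma$ lies in the first quadrant. Consequently
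\[
 \im\psi=\re\gamma=\frac{\im\gamma^2}{2\im\gamma}\geq\frac{c\im\theta}{2|\gamma|}\geq3\im\theta
\]
if the radius of the half disc is at most $2r_0$, say. By evenness $\im\psi\geq3|\im\theta|$ in the half disc below $-\alpha_0$. We take $r_0$ so small that $|t_*|<\alpha_0-r_0$ and $h(t)=t-t_*$ for $|t|\leq\alpha_0+r_0$. Since $|\mu_0|\leq2$, we have $\im\Phi>0$ for $|t\mp\alpha_0|\leq r_0$ and small $\delta$.

For $|t|\leq\alpha_0-r_0$ the function $\Phi$ is real analytic and strictly convex, whence
\[
 \im\Phi(t+i\delta h(t))=\delta(t-t_*)\Phi'(t)+{\rm O}(\delta^3|t-t_*|^3)\geq c\delta(t-t_*)^2
\]
for small $\delta$. For $\alpha_0+r_0\leq|t|\leq\pi$ we have $\im\Phi\geq c$ when $\delta=0$, and so $\im\Phi>0$ for small $\delta$. Fixing $\delta$ and shifting the parameter by $t_*$ gives (ii).
\end{proof}

\section{The Large Distance Asymptotics and Lattice Sums}

Throughout this section a regular point and its co-ordinate $\lambda$ are fixed. Let $I=[-2,2]$ if $J_1=J_2$, and otherwise let $I$ be a sufficiently small closed interval centred at $0$. The critical points of Lemma \ref{contour} are non-degenerate, so they continue to a critical point $\theta_*(\mu,\lambda)$ which is analytic on $I\times\D$. Put $\psi_*=\psi(\theta_*)$ and
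\begin{equation}
 \tau(\mu,\lambda)=\mu\theta_*+\psi_*,\qquad P(\mu,\lambda)=(\theta_*,\psi_*) .
\end{equation}
Then $Q(P)=0$, $\partial_\mu\tau=\theta_*$, $\partial_\mu^2\tau=-1/\psi''(\theta_*)$ and $\partial_\lambda\tau=(\partial_\lambda\psi)(\theta_*)$. In particular the function $T(M,N)=N\tau(M/N,\lambda)$ has the gradient $P(M/N,\lambda)$.

\begin{lemma}\label{tau}
We have $\im\tau\geq c\im\lambda$ on $I\times\D^+$. If $\mu_*\in I$ and $P_*=P(\mu_*,0)$ is real, then at this point $\partial_\lambda\tau>0$ and $\im\psi''\geq0$, and
\begin{equation}
 |\tau(\mu,0)-P_*\cdot(\mu,1)|\geq c(\mu-\mu_*)^2,\qquad\mu\in I .
\label{quad}
\end{equation}
If $J_1\neq J_2$ then $P(\mu,0)$ is real only for $\mu=0$, where it equals $(\theta_0,\psi_0)$.
\end{lemma}
\begin{proof}
If $J_1=J_2$ then $\tau$ is real for real $\lambda$, and by (\ref{psi}) we have $\partial_\lambda\tau>0$ and $\partial_\mu^2\tau<0$ at $\lambda=0$. This gives all the assertions. If $J_1\neq J_2$ then $\theta_*(0,\lambda)=\theta_0$, so that
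\[
 \tau=\psi_0+\lambda+\theta_0\mu-\frac{\mu^2}{2\psi''(\theta_0)}+{\rm O}(\mu^3).
\]
By Lemma \ref{contour}(ii) we have $\im\psi''(\theta_0)>0$. Hence $\im\tau\geq\im\lambda+c\mu^2$, and again all the assertions follow.
\end{proof}

\begin{proposition}\label{asym}
There is a disc $\D$ such that, for all $n\geq1$, $N\geq1$ and $\mu=M/N\in I$,
\begin{equation}
 f_n(M,N)=e^{inN\tau(\mu,\lambda)}A_n(M,N;\lambda)
\end{equation}
with $A_n$ holomorphic in $\D$. For each $m\geq1$ there is a constant $C_m$ with
\begin{equation}
 |A_n(M,N;\lambda)|\leq\frac{C_m^nn^{n/2}}{n!}N^{-m^2/2},\qquad n=m,m+2,m+4,\ldots .
\label{Abound}
\end{equation}
For fixed $n$ and $K$, uniformly in $\mu$ and $\lambda$,
\begin{equation}
 A_n(M,N;\lambda)=\sum_{j=0}^{K-1}a_{n,j}(\mu,\lambda)N^{-n^2/2-j}+{\rm O}(N^{-n^2/2-K}) .
\label{Aexp}
\end{equation}
The coefficients are smooth on $I\times\D$ and holomorphic in $\lambda$. With a constant $d_n>0$ depending only on $n$, and the principal branch of the power,
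\begin{equation}
 a_{n,0}=d_nk^{\lfloor n^2/2\rfloor}\Delta(\theta_*)^{-n^2}\left(-i\psi''(\theta_*)\right)^{-n^2/2} .
\label{a0}
\end{equation}
\end{proposition}
\begin{proof}
By compactness it is enough to treat $\mu$ near a point $\mu_0$ as in Lemma \ref{contour}. Integration along $\vartheta$ continues $f_n$ to $\D$. For $(\mu,\lambda)$ near $(\mu_0,0)$ we may use instead the translated curve
\[
 \theta(t)=\vartheta(t)+\theta_*(\mu,\lambda)-\theta_*(\mu_0,0).
\]
The function $\im(\Phi(\theta(t))-\tau)$ vanishes together with its first derivative at $t=0$, and its second derivative is uniformly close to that at $(\mu_0,0)$. Therefore
\begin{equation}
 \im(\Phi(\theta(t))-\tau)\geq ct^2,\qquad|t|\leq\pi ,
\label{gauss}
\end{equation}
in a neighbourhood of $(\mu_0,0)$ which does not depend on $n$.

The quotient $(y-\tilde y)/(1-x\tilde x)$ is holomorphic and antisymmetric, so $|G(\theta(t),\theta(\tilde t))|\leq C|t-\tilde t|^2$. Apply Lemma \ref{Had} and (\ref{gauss}), and bound each of the last $n-m$ integrals by a constant. This gives
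\[
 |A_n|\leq\frac{C_m^nn^{n/2}}{n!}\int_{\R^m}\prod_{i<j}(t_i-t_j)^2\prod_{j=1}^me^{-cNt_j^2}dt_j ,
\]
and (\ref{Abound}) follows by scaling.

For fixed $n$ the part of the integral outside a neighbourhood of $t_1=\cdots=t_n=0$ is exponentially small, by (\ref{gauss}). To the rest we apply Laplace's method with a complex phase \cite[Theorem 7.7.5]{Ho}, which is uniform in the parameters. It gives an expansion in the powers $N^{-n/2-j}$, $j\geq0$. The $j$-th coefficient is obtained by applying a differential operator of order $2j$, built from the derivatives of the phase, to the amplitude at the critical point. From Proposition \ref{Pfaff} we see that near $(\theta_*,\theta_*)$
\[
 G(\theta,\tilde\theta)=\frac{k(\theta-\tilde\theta)^2}{4\Delta(\theta_*)^2}\left(1+{\rm O}(|\theta-\theta_*|+|\tilde\theta-\theta_*|)\right).
\]
So the amplitude vanishes to order $n(n-1)$, and the expansion begins with $N^{-n^2/2}$. The first coefficient is
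\[
 \frac{k^{\lfloor n/2\rfloor}}{n!\,(2\pi\Delta)^n}\left(\frac{k}{4\Delta^2}\right)^{n(n-1)/2}
 \int\prod_{i<j}(u_i-u_j)^2\prod_{j=1}^ne^{i\psi''u_j^2/2}du_j ,
\]
where each $u_j$ runs along the line $\vartheta'(0)\R$. Rotating and scaling this line gives (\ref{a0}). The coefficients obtained from different $\mu_0$ agree at rational $\mu$, by the uniqueness of asymptotic expansions, and hence on the whole of each overlap.
\end{proof}

We next reduce the susceptibility to sums over the cone $M/N\in I$.

\begin{lemma}\label{cone}
There are a smooth function $\varphi\geq0$ supported in the interior of $I$, finitely many vectors $q_j$, and a function $H$ holomorphic near $\lambda=0$, such that in $\D^+$
\begin{equation}
 \hchi_\pm=H+\sum_{n\in\cN_\pm}X_n,\qquad
 X_n=\sum_j\sum_{N\geq1}\sum_{M\in\Z}\varphi(M/N)e^{-iq_j\cdot v}f_n(M,N) .
\label{Xn}
\end{equation}
If $J_1=J_2$ the $q_j$ are the four rotations of $q$ through multiples of $\pi/2$, and $\varphi>0$ on $[-1,1]$. If $J_1\neq J_2$ there are two $q_j$, both zero, and $\varphi(0)=1$.
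\end{lemma}
\begin{proof}
Let $J_1=J_2$. Choose $\varphi$ even, positive on $[-1,1]$, and with $\varphi(\mu)+\varphi(1/\mu)=1$ for $\mu\neq0$. Extend $\varphi(M/N)$ by zero to $N\leq0$. Its four rotations then add up to one on $\Z^2\setminus\{0\}$. The function $\sum_nf_n(v)=C(v)/\xi_\pm$ is invariant under these rotations for real temperatures, and so throughout $\Omega_\pm$. This gives (\ref{Xn}) with $H=C(0)/\xi_\pm$. That is $1/\xi_+$ or $1/\xi_--1$, and is holomorphic at $s_0$ because $s_0^4\neq1$.

Let $J_1\neq J_2$. Choose $\varphi$ equal to one on an interval $[-\mu_1,\mu_1]$. Since $f_n$ is even in $N$, the remainder $H$ is a sum of terms $f_n(M,N)$ with bounded coefficients and $|M|\geq\mu_1|N|$. As $\psi'(\theta_0)=0$, Lemma \ref{contour}(ii) gives for small $\eta>0$ and $|t|\leq\pi$
\[
 \im\psi(\theta_0+t\pm i\eta)\geq ct^2-C\eta(|t|+\eta)-C|\lambda|\geq-C'(\eta^2+|\lambda|).
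\]
Choose $\eta$ and then $\D$ so that the right-hand side exceeds $-\mu_1\eta/2$. On the contour $\im\theta=\eta\sgn M$ we then have $|x^My^{|N|}|\leq e^{-\eta|M|/2}\leq e^{-c|v|}$. As in Proposition \ref{holo}, the series for $H$ converges uniformly in the whole of $\D$.
\end{proof}

By (\ref{Aexp}) each $X_n$ is built from sums of the form
\begin{equation}
 S(\lambda)=\sum_{N\geq1}\sum_{M\in\Z}N^{-\nu}b(M/N,\lambda)e^{inT(v)-iq_j\cdot v},\qquad\lambda\in\D^+ .
\label{S}
\end{equation}
Here $\nu\in\R$, and $b$ is smooth on $\R\times\D$, holomorphic in $\lambda$ and zero for $\mu\notin I$. We call $p\in q_j+2\pi\Z^2$ a {\it resonance} of $(n,q_j)$ if $p=nP(\mu_p,0)$ for some $\mu_p\in I$. There are finitely many resonances, and $\mu_p$ is unique by (\ref{quad}).

\begin{proposition}\label{sums}
If $(n,q_j)$ has no resonance then every derivative of $S$ is bounded in $\D^+$ near $0$. In general, if $\nu<3/2$ and $\lambda\to0$ non-tangentially in $\D^+$, then
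\begin{equation}
 (-i\lambda)^{3/2-\nu}S(\lambda)\to
 \sqrt{2\pi}\,\Gamma(\tfrac32-\nu)\,n^{\nu-2}\sum_pb\,\left(-i\psi''(\theta_*)\right)^{1/2}(\partial_\lambda\tau)^{\nu-3/2} .
\label{Slim}
\end{equation}
The sum is over the resonances, and each term is evaluated at $(\mu_p,0)$.
\end{proposition}
\begin{proof}
Let $\rho(N)$ be smooth, zero for $N\leq1/2$ and one for $N\geq1$. For $\lambda\in\D^+$ Lemma \ref{tau} shows that $\rho N^{-\nu}be^{inT}$ is a Schwartz function on $\R^2$. Poisson summation gives
\[
 S=\sum_{p\in q_j+2\pi\Z^2}S_p,\qquad
 S_p=\int_{\R^2}\rho(N)N^{-\nu}b(M/N,\lambda)e^{i(nT(v)-p\cdot v)}dM\,dN .
\]
The gradient $V=nP(M/N,\lambda)-p$ of the phase is homogeneous of degree zero. For small $\lambda$ we have $|V|\geq c(1+|p|)$ on the support, for all non-resonant $p$. The operator $-i|V|^{-2}\bar V\cdot\nabla$ fixes the exponential, and each integration by parts with it gains a factor ${\rm O}((1+|p|)^{-1}|v|^{-1})$ in the amplitude. As the exponential has modulus at most one, $S_p={\rm O}((1+|p|)^{-3})$ uniformly in $\lambda$. So the non-resonant terms have a bounded sum. The derivative of (\ref{S}) is a sum of two expressions of the same form, with $\nu$ and $\nu-1$, and the first assertion follows.

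Let $p$ be a resonance and $\nu<3/2$. Replacing $\rho$ by one on $N>0$ changes $S_p$ by ${\rm O}(1)$. Putting $M=\mu N$ and integrating over $N$ we find
\[
 S_p=\Gamma(2-\nu)\int_Ib(\mu,\lambda)(-i\Psi)^{\nu-2}d\mu+{\rm O}(1),\qquad\Psi=n\tau(\mu,\lambda)-p\cdot(\mu,1).
\]
In a non-tangential sector $|\Psi|\geq\im\Psi\geq c|\lambda|$, while $|\Psi|\geq c(\mu-\mu_p)^2-C|\lambda|$ by (\ref{quad}). Together these give $|\Psi|\geq c((\mu-\mu_p)^2+|\lambda|)$. Near $(\mu_p,0)$,
\[
 -i\Psi=A(\mu-\mu_p)^2+B+{\rm o}((\mu-\mu_p)^2+|\lambda|),\qquad
 A=\frac{in}{2\psi''},\quad B=-in\lambda\,\partial_\lambda\tau ,
\]
where $\re A\geq0$, $A\neq0$ and $\re B>0$. Substitute $\mu=\mu_p+|\lambda|^{1/2}u$. The rescaled integrand is dominated by $C(1+u^2)^{\nu-2}$, which is integrable, so we may replace $-i\Psi$ by its leading part and $b$ by $b(\mu_p,0)$. Finally
\[
 \Gamma(2-\nu)\int_\R(Au^2+B)^{\nu-2}du=\sqrt\pi\,\Gamma(\tfrac32-\nu)A^{-1/2}B^{\nu-3/2} .
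\]
This is a beta integral for $A,B>0$, and it extends to our values by analytic continuation and continuity. It gives (\ref{Slim}).
\end{proof}

\section{The Natural Boundary and Differential Transcendence}

We can now describe the full susceptibility at any regular point.

\begin{proposition}\label{local}
Consider a regular point of $\partial\Omega_\pm$ of order $n\leq\infty$.
\begin{enumerate}
\item[(i)] If $0\leq\ell<n^2/2-2$ then the $\ell$-th derivative of $\hchi_\pm$ is bounded in $\Omega_\pm$ near the point.
\item[(ii)] If $n<\infty$ and $\ell=\lfloor n^2/2\rfloor$ then there is a constant $L\neq0$ such that
\begin{equation}
 \frac{d^\ell\hchi_\pm}{d\lambda^\ell}=(L+{\rm o}(1))(-i\lambda)^{(n^2-3)/2-\ell}
\label{main}
\end{equation}
as $\lambda\to0$ non-tangentially. The exponent is $-1$ for odd $n$ and $-3/2$ for even $n$.
\end{enumerate}
\end{proposition}
\begin{proof}
We use (\ref{Xn}), and treat in turn the large particle numbers, those less than $n$, and $n$ itself. All particle numbers lie in $\cN_\pm$.

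If $A$ is holomorphic in $\D$, then Cauchy's estimates and Lemma \ref{tau} give, in the upper half of a smaller disc and for all $r,N\geq1$,
\begin{equation}
 \left|\partial_\lambda^\ell\left(e^{irN\tau}A\right)\right|\leq C_\ell(rN)^\ell\sup_\D|A| .
\label{Cauchy}
\end{equation}
There are ${\rm O}(N)$ values of $M$ for each $N$. So (\ref{Abound}) implies, for $m\in\cN_\pm$,
\begin{equation}
 \sum_{r\geq m}|\partial_\lambda^\ell X_r|\leq C\sum_{r\geq m}\frac{r^\ell C_m^rr^{r/2}}{r!}\sum_{N\geq1}N^{1+\ell-m^2/2}<\infty
 \qquad\text{if }\ell<m^2/2-2 .
\label{tail}
\end{equation}

Next let $r<n$. A resonance of $(r,q_j)$ would give a solution of (\ref{order}) with $r$ in place of $n$, after a rotation if $J_1=J_2$. So there is none. Insert (\ref{Aexp}) into $X_r$ with $K=\ell+2$. The explicit terms have bounded derivatives by Proposition \ref{sums}, and the $\ell$-th derivative of the remainder is bounded by (\ref{Cauchy}). Hence each derivative of $X_r$ is bounded near $0$. Part (i) now follows from (\ref{tail}), with $m=n$ if $n$ is finite and with a large $m$ otherwise.

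For (ii) put $\nu=n^2/2-\ell$, which is $0$ or $1/2$. Since (\ref{tail}) applies with $m=n+2$, we have $\partial_\lambda^\ell\hchi_\pm=\partial_\lambda^\ell X_n+{\rm O}(1)$. By (\ref{Aexp}) and Cauchy's estimates
\[
 \partial_\lambda^\ell f_n=e^{inN\tau}\left[(in\,\partial_\lambda\tau)^\ell a_{n,0}N^{-\nu}+{\rm O}(N^{-\nu-1})\right].
\]
In a non-tangential sector the error term contributes at most $C\sum_NN^{-\nu}e^{-cN|\lambda|}={\rm O}(|\lambda|^{\nu-1})$, which is negligible. Applying (\ref{Slim}) and (\ref{a0}) to the main term we obtain (\ref{main}) with
\begin{equation}
 L=d_n'(ik)^\ell\sum_j\sum_p\varphi(\mu_p)\,\Delta^{-n^2}(-i\psi'')^{-(n^2-1)/2}(\partial_\lambda\tau)^{(n^2-3)/2},\qquad d_n'>0 ,
\label{L}
\end{equation}
where $p$ runs over the resonances of $(n,q_j)$. It remains to show that $L\neq0$.

If $J_1\neq J_2$ the real zeros of $Q$ are $(\theta_0,\pm\psi_0)$ modulo $2\pi$, by (\ref{ImW}). So $n(\theta_0,\psi_0)\in2\pi\Z^2$. By Lemma \ref{tau} this is the only resonance, and (\ref{L}) consists of two equal non-zero terms.

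If $J_1=J_2$ we substitute (\ref{psi}). The powers of $|\sin\psi_*|$ cancel, leaving
\begin{equation}
 L=d_n'(ik)^\ell(is_0)^{-n^2}(-iE_0)^{-(n^2-1)/2}\sum_j\sum_p\frac{\varphi(\mu_p)}{(1-\cos\theta_*\cos\psi_*)^{(n^2-1)/2}} .
\label{Liso}
\end{equation}
Every term of the sum is non-negative. Take a solution $(\theta,\psi)\in[-\pi,\pi]^2$ of (\ref{order}). The vector $(\sin\theta,\sin\psi)$ is non-zero because $0<E_0<2$. After rotating $(\theta,\psi)$ and $q$ through a multiple of $\pi/2$ we therefore have $\sin\psi<0$ and $|\sin\theta|\leq|\sin\psi|$. By (\ref{psi}) the rotated point is $P(\mu,0)$ with $\mu=\sin\theta/\sin\psi\in[-1,1]$. It gives a resonance with $\varphi(\mu)>0$, so the sum is positive.
\end{proof}

Integration of (\ref{main}) shows that the lower derivatives are of smaller size, so (\ref{main}) holds with another non-zero constant in any local co-ordinate, such as $s-s_0$ or $\beta-\beta_0$. It also identifies the leading singular term of $\hchi_\pm$. This is a non-zero multiple of $\lambda^{(n^2-3)/2}$ if $n$ is even or $n=1$, and of $\lambda^{(n^2-3)/2}\log\lambda$ if $n\geq3$ is odd. These are the exponents found by Nickel \cite{Ni} for the individual integrals.

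We call a point of $\partial\Omega_\pm$ {\it singular} if in each of its neighbourhoods some derivative of $\hchi_\pm$ is unbounded. The singular points form a closed set, and $\hchi_\pm$ has no holomorphic extension to a neighbourhood of any of them.

\begin{theorem}\label{iso}
Let $J_1=J_2$ and $q\in\R^2$. The functions $\chi_+$ and $\chi_-$ are holomorphic in $|s|<1$ and $|s|>1$ respectively, and the circle $|s|=1$ is a natural boundary of each.
\end{theorem}
\begin{proof}
The factors $\xi_\pm=(1-s^{\pm4})^{1/4}$ are holomorphic and non-zero in these domains and at all regular points, so we may consider $\hchi_\pm$. The points $(q+2\pi l)/n$ with $l\in\Z^2$ and $n\in\cN_\pm$ are dense in $\R^2$. The corresponding values of $\cos\theta+\cos\psi$ are dense in $[-2,2]$, and so the regular points of finite order are dense on the circle. Each of them is singular by Proposition \ref{local}(ii).
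\end{proof}

\begin{theorem}\label{aniso}
Let $J_1\neq J_2$ and $q=0$. Every point of $\partial\Omega_-$ is singular for $\hchi_-$. Every regular point of type $0$ of $\partial\Omega_+$ is singular for $\hchi_+$, and so is every point of $\partial\Omega_+$ sufficiently near $\beta_c$.
\end{theorem}
\begin{proof}
Near a regular point the boundary is the arc of real $\lambda$. Its points are regular and of the same type, and the real zeros of $Q$ at the point $\lambda$ are $(\theta_0,\pm(\psi_0+\lambda))$. Suppose that the phase is $-$, or that $\theta_0=0$. Then $n\theta_0\in2\pi\Z$ for all $n\in\cN_\pm$, so the point $\lambda$ has finite order whenever $n(\psi_0+\lambda)\in2\pi\Z$ for some $n\in\cN_\pm$. Such points are dense on the arc, and are singular by Proposition \ref{local}(ii). Lemma \ref{dense} completes the proof.
\end{proof}

The two parts of Proposition \ref{local} together say that there are arcs of the natural boundary on which the susceptibility has any prescribed number of continuous derivatives. This is incompatible with a differential equation.

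\begin{theorem}\label{trans}
Let $J_1,J_2>0$. Neither $\chi_+(\beta;0)$ nor $\chi_-(\beta;0)$ satisfies an equation
\begin{equation}
 R\left(\beta;\chi,\frac{d\chi}{d\beta},\ldots,\frac{d^r\chi}{d\beta^r}\right)=0
\label{ADE}
\end{equation}
in which $R(\beta;u_0,\ldots,u_r)$ is a non-zero polynomial in $u_0,\ldots,u_r$ whose coefficients are meromorphic functions of $\beta\in\C$. If $J_1=J_2$ the same holds for every wave vector.
\end{theorem}
\begin{proof}
Suppose that $\chi_\pm$ satisfies such an equation. Then it generates, together with its derivatives, a field of finite transcendence degree over the meromorphic functions. As $\xi_\pm$ is algebraic over these, $f=\hchi_\pm$ satisfies an equation of the same kind. Choose one with entire coefficients, with $r$ minimal, and then with minimal degree in $u_r$. It holds throughout $\Omega_\pm$, regarded as a domain in the $\beta$-plane. By minimality the function
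\[
 \Sigma(\beta)=\frac{\partial R}{\partial u_r}(\beta;f,\ldots,f^{(r)})
\]
is not identically zero.

By Theorems \ref{iso} and \ref{aniso} there is a compact arc of regular boundary points, near $\beta_c$, all of which are singular. Only finitely many of them have any given finite order. So there is a subarc on which every order $n$ satisfies $n^2/2-2>r+1$. By Proposition \ref{local}(i) the derivatives of $f$ up to order $r+1$ are bounded near each point of this subarc, and hence $f,\ldots,f^{(r)}$ and $\Sigma$ extend continuously to it. If $\Sigma$ vanished on the whole subarc it would vanish identically, by Schwarz reflection. Let $\beta_1$ be a point of the subarc with $\Sigma(\beta_1)\neq0$.

By the implicit function theorem, in $\Omega_\pm$ near $\beta_1$ we have
\[
 f^{(r)}=F(\beta,f,\ldots,f^{(r-1)}),
\]
where $F$ is holomorphic near the limit of its arguments at $\beta_1$. If $r=0$ this continues $f$ across $\beta_1$. If $r\geq1$, apply Cauchy's existence theorem with the initial values of $f$ at a point of $\Omega_\pm$ close to $\beta_1$. The solution is holomorphic in a disc whose radius stays bounded below as that point approaches $\beta_1$, and so it continues $f$ across $\beta_1$. In either case $\beta_1$ is not singular, which is a contradiction.
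\end{proof}

The theorem includes equations with polynomial coefficients in any of the usual variables, such as the temperature, $s_j$, $k$ or $\tanh\beta J_j$, since all of these are meromorphic in $\beta$. It also gives the assertion about D-finiteness conjectured by Guttmann and Enting.

\begin{corollary}
The high temperature series of the susceptibility in the two variables $t_j=\tanh\beta J_j$ is not D-finite.
\end{corollary}
\begin{proof}
D-finiteness of a power series is preserved by the substitution $t_1=t_2$ \cite{Li}. The isotropic susceptibility would then satisfy a linear equation of the form (\ref{ADE}).
\end{proof}

\begin{remark}
The case $n=1$ provides a check on (\ref{Liso}). There $d_1'=1$ and the weights $\varphi(\mu_p)$ add up to one, so that $\hchi_+\sim1/(s_0\lambda)$. This agrees with the exact one particle term $1/Q(q)$.
\end{remark}

\begin{remark}
By (\ref{Abound}) and the proof of Lemma \ref{cone}, each single correlation $C(v)$ continues holomorphically across every regular point. For the diagonal correlations this is in accord with their description by the sixth Painlev\'e equation. The natural boundary is created entirely by the summation over the lattice.
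\end{remark}

\begin{remark}
The natural boundary passes through the physical critical point. For $J_1=J_2$ and $u=|\beta-\beta_c|$, neither $\chi_+$ nor $\chi_-$ can be a finite sum of terms $u^aF(u,u\log u)$ with $F$ holomorphic at the origin, because such a sum continues to small $u$ with $|\arg u|<\pi$. Critical expansions of this form, such as those proposed in \cite{ONGP}, therefore cannot converge absolutely to the susceptibility.
\end{remark}

\begin{remark}
For unequal couplings in the high temperature phase, the regular points of type $\pi$ have infinite order, since $n\pi\notin2\pi\Z$ for odd $n$. By Proposition \ref{local}(i) the susceptibility is infinitely differentiable up to these arcs. We have not decided whether it continues analytically across them. Nor have we determined the form of the singularities at the non-regular points, such as $s^4=1$. Neither matter enters the proofs of Theorems \ref{iso} and \ref{trans}.
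\end{remark}

\end{document}
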